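# Fano and Calabi–Yau manifolds of small codimension are complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that every smooth subvariety of $\mathbb P^N$ of codimension $c$ and dimension $n\ge\max(c^2,Cc)$ is either a complete intersection or of general type. For Fano manifolds of index at least $c$, the linear bound $n\ge Cc$ suffices. With no hypothesis on the codimension, we prove that a smooth $X\subset\mathbb P^N$ with $\omega_X\cong\mathcal O_X(-\iota)$ is a complete intersection if $\iota\ge N/2+1$ or $\iota\ge 3(n+1)/4$.

## 1. Introduction

Throughout, $X\subset\mathbb P^N$ is a smooth connected complex projective variety of dimension $n\geq 1$, codimension $c\ge1$ and degree $d$. When $\omega_X\cong\mathcal O_X(-\iota)$, we call $\iota$ the *index*. By the Barth–Larsen theorem, the index is defined whenever $n\ge c+2$. Then $X$ is Fano, Calabi–Yau or of general type according as $\iota>0$, $\iota=0$ or $\iota<0$.

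Hartshorne [Ha] conjectured that $X$ is a complete intersection if $n>2c$. Ionescu and Russo [IR] singled out the Fano case. The main known results are of four kinds.

* **Small degree or few equations.** $X$ is a complete intersection if $d$ is small compared with $n$ (Barth–Van de Ven [Ba]; see also [ESS] and the recent [Pr]). The same holds if $X$ is cut out as a scheme by at most $N/2$ equations (Faltings [Fa]), or by equations of degree at most $N/(2c)$ (Bertram–Ein–Lazarsfeld [BEL]).
* **Quadratic equations.** The conjecture holds if $X$ is cut out by quadrics [IR].
* **Codimension two.** Ran [Ra], Ballico–Chiantini [BC] and Holme–Schneider [HS] gave numerical criteria. These settle the Fano case for $c=2$.
* **Index at least $n-2$.** These manifolds were classified by Kobayashi–Ochiai, Fujita and Mukai [KO, Fj, Mu].

There has also been recent progress [Fe] on a consequence of the conjecture, the nonvanishing of the top polar class.

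Fano complete intersections of codimension $c$ have degrees up to about $(N/c)^c$, far beyond the degree criteria. To my knowledge, for no $c\ge3$ was it known that Fano manifolds of codimension $c$ and large dimension are complete intersections. We prove this for every $c$.

**Theorem A.** *There is an absolute constant $C\geq 3$ with the following property. If $n\ge Cc$ and $X$ is not of general type, then $X$ has the degree, Chern classes and Hilbert polynomial of a complete intersection. If moreover*
$$n+(c-1)\iota\ge c^2,\tag{$*$}$$
*in particular if $n\ge c^2$ or $\iota\ge c$, then $X$ is a complete intersection.*

For large index, no assumption on the codimension is needed.

**Theorem B.** *If $\omega_X\cong\mathcal O_X(-\iota)$ with $\iota\ge N/2+1$, then $X$ is a complete intersection.*

**Theorem C.** *If $\omega_X\cong\mathcal O_X(-\iota)$ with $\iota\ge 3(n+1)/4$, then $X$ is a complete intersection.*

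The Grassmannian $\mathrm{Gr}(2,5)\subset\mathbb P^9$ and the spinor tenfold in $\mathbb P^{15}$ are not complete intersections. Both satisfy $\iota=(N+1)/2=(3n+2)/4$, so they miss each bound by the smallest possible amount.

Theorem B contains the criterion of [BEL], since equations of degree at most $\delta$ give $N+1-\iota\le c\delta$. Theorem C classifies embedded Fano manifolds of every coindex $e=n+1-\iota$ in dimensions $n\ge4e-1$. For $e=2$ and $e=3$ it gives exactly the thresholds $7$ and $11$ in the lists of Fujita and Mukai.

We also prove an explicit variant of Theorem A.

**Theorem D.** *If $c\ge2$, $n\ge3c$ and $\iota\ge2^c-3$, then $X$ is a complete intersection.*

These results do not prove Hartshorne's conjecture in full. Varieties of general type are not treated. The constant $C$ comes from a compactness argument and is not computed. When $(*)$ fails, Theorem A gives only the numerical conclusion.

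**Method.** We start from the polar classes $[M_j]$ of $X$ (see Piene [Pi]). For $n\ge3c$ there are algebraic integers $a_1,\dots,a_c$, which we call the *polar roots*, such that
$$\sum_j\deg[M_j]\,t^j\equiv \frac{d}{\prod_i(1-a_it)}\pmod{t^{n+1}}.$$
For a complete intersection, the numbers $a_i+1$ are the degrees of the equations.

Section 3 proves a converse: if the polar roots are integers, $\iota\ge0$ and $(*)$ holds, then $X$ is a complete intersection. Kodaira vanishing produces the equations. Loci of lines through a fixed pole that meet $X$ to high order then show that the equations are transversal. This develops Ran's multisecant idea [Ra] from codimension two.

Sections 4–6 prove that the polar roots are integers. Section 4 combines total positivity with Schwarzenberger's conditions [Sc], in the spirit of Pólya's theorem on integer-valued functions. Section 5 uses Chern classes on the variety of lines through a point; related computations appear in [AC].

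## 2. Preliminaries

We use the following theorems.

**(BL)** (Barth–Larsen [La].) We have $\pi_j(\mathbb P^N,X)=0$ for $j\le n-c+1$, and $H^j(\mathbb P^N,\mathbb Z)\to H^j(X,\mathbb Z)$ is bijective for $j\le n-c$.

**(Z)** (Zak [Za].) Let $X$ be nondegenerate. The locus where a given hyperplane is tangent to $X$ has dimension at most $c-1$. If the secant variety $\operatorname{Sec}X$ is not $\mathbb P^N$, then $\dim\operatorname{Sec}X\ge 3n/2+1$.

**(FH)** (Fulton–Hansen [FH].) If the union $\operatorname{Tan}X$ of the embedded tangent spaces has dimension less than $2n$, it equals $\operatorname{Sec}X$.

**(L)** (Mori, Wiśniewski [Wi], Hwang [Hw, §1 and Theorem 2.5].) If $\iota\ge(n+3)/2$, then $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O_X(1)$ and $X$ is covered by lines. For general $x\in X$, the lines in $X$ through $x$ form a smooth irreducible nondegenerate subvariety $\mathcal L\subset\mathbb P(T_xX)$ of dimension $\iota-2$.

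**(TP)** (Aissen–Edrei–Schoenberg–Whitney [AESW].) Let $g_0=1$ and $g_j=0$ for $j<0$. If all minors of $(g_{j-i})_{i,j\ge0}$ are nonnegative, then
$$\sum_j g_jt^j=\exp(\gamma t)\prod_i\frac{1+x_it}{1-y_it},$$
where $\gamma,x_i,y_i\ge0$ and $\sum(x_i+y_i)<\infty$.

### Polar roots

Assume $n\ge3c$. Let $h$ be the hyperplane class and $\mathcal N$ the normal bundle. The bundle $E=\mathcal N(-1)$ is a quotient of $\mathcal O_X^{N+1}$. By (BL), $c_j(E)=e_jh^j$ with $e_j\in\mathbb Z$. Define algebraic integers $a_i$ and $d_i$ by
$$\sum_je_jt^j=\prod_{i=1}^c(1+a_it),\qquad d_i=a_i+1.$$
The total polar class is $c(E^\vee)^{-1}$, so these are the $a_i$ of the introduction.

Adjunction and the self-intersection formula $c_c(\mathcal N)=dh^c$ give
$$e_1=\sum a_i=n+1-\iota,\qquad d=\prod d_i.\tag{1}$$
Schur classes of a globally generated bundle are nonnegative [Fu, Example 12.1.7]. Hence
$$s_\lambda(a_1,\dots,a_c)\ge0\quad\text{for }|\lambda|\le n.\tag{2}$$
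In particular all $e_j\ge0$, so every real $a_i$ is nonnegative.

Regard $\mathcal O_X$ and $E$ as sheaves on $\mathbb P^N$. Grothendieck–Riemann–Roch and (1) give
$$\operatorname{ch}(\mathcal O_X)=\prod_i\bigl(1-\exp(-d_ih)\bigr),\qquad \operatorname{ch}(E)=\operatorname{ch}(\mathcal O_X)\sum_i\exp(a_ih)\tag{3}$$
in $H^*(\mathbb P^N,\mathbb Q)$. Write $d_\Sigma=\sum_{i\in\Sigma}d_i$, and regard $\binom zj$ as a polynomial in $z$. Then
$$\chi(\mathcal O_X(k))=\sum_{\Sigma\subset\{1,\dots,c\}}(-1)^{|\Sigma|}\binom{N+k-d_\Sigma}{N}.\tag{4}$$

## 3. From integral polar roots to equations

**Proposition 1.** *Suppose that $n\ge3c$, that $\iota\ge0$, that $(*)$ holds, and that all $a_i$ are integers. Then $X$ is a complete intersection of type $(d_1,\dots,d_c)$.*

*Proof.* Order the roots so that $1\le d_1\le\dots\le d_c$. Let $I\subset S=\mathbb C[x_0,\dots,x_N]$ be the ideal of $X$. By induction on $m\le c$, we construct forms $f_1,\dots,f_m\in I$ of degrees $d_1,\dots,d_m$ whose differentials are independent at every point of $X$.

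Given such forms, put $J=(f_1,\dots,f_m)$ and $Y=V(J)$. Every component of $Y$ has dimension at least $N-m\ge c$, so it meets $X$. Along the connected variety $X$, the scheme $Y$ is smooth of codimension $m$. Thus $Y$ is an irreducible, generically reduced complete intersection, and $J$ is prime. If $m=c$, then $Y=X$ and we are done.

Suppose $m<c$, and put $b=c-m$ and $k=d_{m+1}$. The normal bundle $\mathcal N'$ of $X$ in $Y$ has rank $b$. It is the kernel of $\mathcal N\to\bigoplus_{i\le m}\mathcal O_X(d_i)$, so
$$c(\mathcal N')=\prod_{i>m}(1+d_ih).$$

**Step 1: a new equation.** Since $k+\iota>0$, Kodaira vanishing gives $h^0(\mathcal O_X(k))=\chi(\mathcal O_X(k))$. Every $d_\Sigma$ is at most $N+1$, so by (4) this number is the coefficient of $t^k$ in
$$(1-t)^{-N-1}\prod_{i=1}^c(1-t^{d_i}).$$
Comparing with the Hilbert series of $S/J$, we get
$$\dim(S/I)_k\le h^0(\mathcal O_X(k))=\dim(S/J)_k-\#\{i>m:d_i=k\}.$$
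Hence there is $f\in I_k\setminus J$. As $J$ is prime, there is a vector $y\in\mathbb C^{N+1}$ with $[y]\in Y$ and $f(y)\ne0$.

The form $f$ defines a section $df$ of $\mathcal N'^\vee(k)$. It remains to show that this section has no zeros, for then we can take $f_{m+1}=f$.

**Step 2: contact loci with pole $y$.** For $1\le j\le k$, put
$$\Pi_j(t)=t(t-t_2)\cdots(t-t_j).$$
Let $W_j\subset\mathbb P^{N+j-1}$ be the closed set of points $[x:t_2:\dots:t_j]$, with $x\in\mathbb C^{N+1}$, such that

* $f_i(x+ty)=0$ identically in $t$, for all $i\le m$;
* $\Pi_j(t)$ divides $g(x+ty)$, for all homogeneous $g\in I$.

On $W_j$ we have $x\ne0$. Otherwise $\Pi_j$ would divide $f(ty)=t^kf(y)$, and all the $t_i$ would vanish too. Since $t$ divides $\Pi_j$, we have $[x]\in X$. Linear projection therefore gives a finite morphism $\xi:W_j\to X$ with $\xi^*\mathcal O(1)=\mathcal O(1)$.

Let $T$ be an irreducible component of $W_j$, with homogeneous coordinate ring $A$. For homogeneous $g\in I$ write
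$$g(x+ty)=\Pi_j(t)R_g(t)\quad\text{in }A[t].$$
Then $R_g$ is homogeneous of degree $\deg g-j$. Moreover $R_{f_i}=0$ for $i\le m$, and $R_{ug}=u(x+ty)R_g$ for $u\in S$. So $g\mapsto R_g(0)$ is a graded $S$-linear map $I/(J+I^2)\to A(-j)$. It defines a homomorphism
$$\rho_T:\xi^*\mathcal N'^\vee\longrightarrow\mathcal O_T(-j).$$

**Step 3: the dimension of $W_k$.** Put
$$w_j=n-\sum_{i\le m}a_i-(j-1)(b-1).$$
For $j\le k$, the ordering of the roots, (1) and $(*)$ give
$$w_j\ge w_k\ge n-\sum_{i<c}a_i=\iota-1+a_c\ge\iota-1+\frac{n+1-\iota}{c}>c-1.$$
Thus $w_j\ge c$. We claim that $\dim W_j\ge w_j$ for $1\le j\le k$.

For $[x]\in X$, the coefficients of $t^0$ and $t^{d_i}$ in $f_i(x+ty)$ vanish. So $W_1$ is cut out in $X$ by $\sum_{i\le m}a_i$ forms of positive degree. This proves the claim for $j=1$.

Let $j<k$, and let $T$ be a component of $W_j$ of dimension at least $w_j\ge b$. The class
$$c_b\bigl(\xi^*\mathcal N'(-j)\bigr)=\prod_{i>m}(d_i-j)\,\xi^*h^b$$
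has positive degree on $T$. Hence $\rho_T$ vanishes at some point $w\in T$.

Let $T'=\operatorname{Proj}A[t_{j+1}]\subset\mathbb P^{N+j}$ be the cone over $T$. Let $V\subset T'$ be the common zero locus of all the $R_g(t_{j+1})$. Then $V\subset W_{j+1}$ and $(w,0)\in V$.

Near $\xi(w)$, the variety $X$ is cut out in $Y$ by $b$ equations. So there are forms $g_1,\dots,g_b\in I$ and a form $u$ not vanishing at $\xi(w)$ such that $uI\subset J+(g_1,\dots,g_b)$. For every $g\in I$ it follows that
$$u(x+ty)R_g(t)\in\bigl(R_{g_1}(t),\dots,R_{g_b}(t)\bigr).$$
Thus, near $(w,0)$, the set $V$ is cut out in $T'$ by $b$ equations. Therefore
$$\dim W_{j+1}\ge\dim T+1-b\ge w_{j+1},$$
which proves the claim.

**Step 4: transversality.** Choose a component $T$ of $W_k$ with $\dim T\ge c$. Comparing leading coefficients gives $R_f=f(y)$. So $\rho_T$ sends $\xi^*df$ to a nonzero constant, and $df$ has no zero on $\xi(T)$.

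Suppose that the zero locus of $df$ has a component $Z$. Its codimension $z$ in $X$ satisfies $z\le b\le c$. Since $2z\le n-c$, (BL) shows that $[Z]$ is a positive multiple of $h^z$. Hence $Z$ meets every closed subvariety of $X$ of dimension at least $z$. In particular it meets $\xi(T)$, a contradiction. ∎

## 4. Proof of Theorem A

By (1), (4) and Proposition 1, it suffices to prove the following.

**Proposition 2.** *There is a constant $C\ge3$ such that all $a_i$ are integers whenever $n\ge Cc$ and $\iota\ge0$.*

Suppose not. Then there is a sequence of varieties with $n/c\to\infty$ and $e_1\le n+1$, each having a polar root outside $\mathbb Z$. All asymptotic notation refers to this sequence. We pass to subsequences and discard initial terms freely.

### 4.1. Location of the roots

**Lemma 3.** *Along a subsequence:*

1. *every $a_i$ lies within distance $o(n)$ of the real interval $[0,n]$, uniformly in $i$;*
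2. *for each $\varepsilon>0$, the number of $i$ with $|a_i|\ge\varepsilon n$ is bounded.*

*Proof.* We use standard identities for symmetric functions [Ma, Chapter I]. We first show that
$$e_j\le(6e_1/j)^j\quad\text{if }j\geq 1\text{ and }jc\le n.\tag{5}$$
The number $e_j^c$ is at most the coefficient of $t^{jc}$ in $(\sum_i e_it^i)^c$. By the dual Cauchy identity, this coefficient is
$$\sum_{|\lambda|=jc}s_{\lambda'}(1^c)\,s_\lambda(a).$$
Only partitions inside a $c\times c$ square contribute. For these, the hook-content formula gives
$$s_{\lambda'}(1^c)\le f^\lambda\frac{(2c)^{jc}}{(jc)!},$$
where $f^\lambda$ is the number of standard tableaux of shape $\lambda$. Now (2) and $\sum f^\lambda s_\lambda(a)=e_1^{jc}$ yield $e_j^c\le(2ce_1)^{jc}/(jc)!$. Since $m!\ge(m/3)^m$, this proves (5).

Pieri's rule and (2) also give $e_{i+j}\le e_ie_j$. Consider the polynomials
$$G_X(t)=\prod_i(1+a_it/n)=\sum_je_j(t/n)^j.$$
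Fix $R\geq 1$ and an integer $j\ge24R$. Eventually $jc\le n$, and always $e_1\le2n$. Using $e_{qj+s}\le e_j^qe_1^s$, we obtain for $|t|\le R$
$$|G_X(t)|\le\sum_{s<j}(2R)^s\sum_{q\ge0}2^{-jq}.$$
By Montel's theorem, a subsequence converges locally uniformly to an entire function $G$, with $G(0)=1$ and $G'(0)\le1$.

Each fixed minor of $(e_{j-i})$ is zero or a skew Schur function of fixed degree in the $a_i$. Skew Schur functions are sums of Schur functions, so by (2) the minor is eventually nonnegative. Thus (TP) applies to $G$. The zeros of $G$ therefore have the form $-1/x_i$ with $0<x_i\le G'(0)\le1$.

The zeros of $G_X$ are the numbers $-n/a_i$ with $a_i\ne0$. Both assertions now follow from Hurwitz's theorem. ∎

### 4.2. Integrality conditions

Put $M=\lfloor(n-c)/2\rfloor$. Call $f\in\mathbb Q[z]$ *integer-valued* if $f(\mathbb Z)\subset\mathbb Z$.

**Lemma 4.** *Let $f$ be integer-valued. Then $\sum_if(a_i)$ lies in $\mathbb Z$ if $\deg f\le M$, and in $\mathbb Z[1/d]$ if $\deg f\le n$.*

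*Proof.* It suffices to treat $f=\binom zj$. Put $u=\exp(h)-1$. The Chern character identifies the topological $K$-group of $\mathbb P^m$ with $\mathbb Z[u]/(u^{m+1})$. We have
$$B(u):=\sum_i\exp(a_ih)=\sum_j\Bigl(\sum_i\binom{a_i}{j}\Bigr)u^j.$$
By (BL), a linear inclusion $\mathbb P^M\subset\mathbb P^N$ is homotopic to a continuous map $g:\mathbb P^M\to X$. Then $\operatorname{ch}(g^*E)=B(u)$ modulo $u^{M+1}$. This gives the first assertion.

By (1) and (3), $\operatorname{ch}(\mathcal O_X)=u^cU(u)$ with $U\in\mathbb Z[u]/(u^{n+1})$ and $U(0)=d$. By (3), also $UB\in\mathbb Z[u]/(u^{n+1})$. Since $U$ is invertible over $\mathbb Z[1/d]$, the second assertion follows. ∎

Let $\alpha_1,\dots,\alpha_r$ be the distinct polar roots outside $\mathbb Z$, with multiplicities $m_1,\dots,m_r$. They form a nonempty Galois-stable set. Lemma 4 remains true for the functional
$$\tau(f)=\sum_{i=1}^rm_if(\alpha_i).$$

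We need one elementary estimate. If $0\le y\le L$ and $\rho\ge1$ are integers and $|z-y|\le\rho$, then
$$\left|\binom zL\right|\le\frac{(y+\rho)!\,(L-y+\rho)!}{\rho!^2\,L!}\le\binom{L+\rho}{\rho}^2\binom Ly^{-1}.\tag{6}$$
This follows by multiplying the inequalities $|z-j|\le|y-j|+\rho$ for $0\le j<L$. If $L=O(n)$ and $\rho=o(n)$, then $\binom{L+\rho}{\rho}=\exp(o(n))$.

From now on, $l=\lfloor n/8\rfloor$.

### 4.3. The number $r$ is bounded

Let $f(z)=\binom{z+l}{2l}$. Eventually $2l+2c\le M$, so the numbers
$$\tau\Bigl(f(z)\binom zs\binom zt\Bigr),\qquad 0\le s,t<r,$$
are integers. By Vandermonde's formula, the determinant of this matrix is
$$\prod_{i=1}^rm_if(\alpha_i)\cdot\left(\frac{\prod_{i<j}(\alpha_j-\alpha_i)}{\prod_{s<r}s!}\right)^2 .$$
It is nonzero, so it has absolute value at least $1$.

By Lemma 3, eventually $|\alpha_i-\alpha_j|\le2n$. The fraction then has absolute value at most
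$$\prod_{s<r}\frac{(2n)^s}{s!}\le(6n/c)^{cr}=\exp(r\cdot o(n)).$$
Since $m_i\le n$, we conclude that
$$\prod_i|f(\alpha_i)|\ge\exp(-r\cdot o(n)).$$

On the other hand, $\binom{2l}{l}=2^{n/4+o(n)}$. By (6) there is a fixed $\varepsilon>0$ such that eventually $|f(z)|\le\exp(-n/10)$ for $|z|\le\varepsilon n$. By Lemma 3, this applies to all but boundedly many $\alpha_i$. For the others, (6) gives $|f(\alpha_i)|\le\exp(O(n))$. Hence $r\,(1/10-o(1))\le O(1)$, so $r$ is bounded.

### 4.4. A nonzero algebraic integer that is too small

Put $\alpha=\alpha_1$, $L=n+2l$ and
$$\beta=\binom{\alpha+l}{L}\ne0.$$
By Lemma 3, each $\alpha_i+l$ is within $o(n)$ of an integer $y\in[l,L-l]$. For such $y$ we have $\binom Ly\ge\binom Ll\ge(L/l)^l\ge10^l$. So (6) gives
$$|\beta'|\le10^{-n/8}\exp(o(n))\quad\text{for every conjugate }\beta'\text{ of }\beta.\tag{7}$$

We now bound the denominator of $\beta$. Put
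$$\Delta=\prod_im_i\prod_{i<j}(\alpha_i-\alpha_j)^2.$$
This is a nonzero rational integer, and $|\Delta|=n^{O(1)}$ because $r$ is bounded. For a prime $p$, set
$$K_p=M-r\ \text{ if }p\mid d,\qquad K_p=n-r\ \text{ if }p\nmid d.$$
Let $v$ be a valuation of $\mathbb Q(\alpha_1,\dots,\alpha_r)$ above $p$, normalized by $v(p)=1$. For any polynomial $f$,
$$\tau\Bigl(f(z)\prod_{j>1}(z-\alpha_j)\Bigr)=m_1f(\alpha)\prod_{j>1}(\alpha-\alpha_j).$$
Expand the product on the left and apply Lemma 4 to the polynomials $z^sf(z)$ with $s<r$. We obtain
$$v(f(\alpha))\ge-v(\Delta)\quad\text{for integer-valued }f\text{ of degree at most }K_p.\tag{8}$$

**Claim.** *We have $-v(\beta)\le6v(\Delta)+\nu_p$, where $\nu_p=\sum_{s:\,p^s>K_p}\lfloor L/p^s\rfloor$.*

Let $\delta=\sup_{j\in\mathbb Z}v(\alpha-j)\geq 0$. If $\delta=\infty$, then $\alpha$ is a $v$-adic limit of integers, so $v(\beta)\ge0$ and the claim holds.

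Otherwise the supremum is attained at some integer $j_0$. For all $j\in\mathbb Z$ we then have
$$v(\alpha-j)=\min(\delta,v(j-j_0))=\sum_{s\ge1,\ p^s\mid j-j_0}(1-\theta_s),$$
where $\theta_s=\min(1,\max(0,s-\delta))$. Among $K$ consecutive integers, at least $\lfloor K/p^s\rfloor$ are divisible by $p^s$. Equality holds for all $s$ for the integers $1,\dots,K$. Subtracting $v(K!)$ gives
$$\max_{y\in\mathbb Z}\left(-v\binom{\alpha+y}{K}\right)=w(K):=\sum_{s\ge1}\theta_s\lfloor K/p^s\rfloor .$$
By (8), $w(K_p)\le v(\Delta)$. Eventually $L<3K_p$ for all $p$, so $\lfloor L/p^s\rfloor\le6\lfloor K_p/p^s\rfloor$ whenever $p^s\le K_p$. Therefore
$$-v(\beta)\le w(L)\le6w(K_p)+\nu_p,$$
which proves the claim.

It follows that $D\beta$ is an algebraic integer, where $D=\Delta^6\prod_pp^{\nu_p}$. We estimate $\sum_p\nu_p\log p$. Each term $\lfloor L/p^s\rfloor$ occurring in it is at most $2$, and the terms are of three types.

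* **Terms with $s\ge2$.** They contribute $O(\sqrt n\log^2 n)$.
* **Terms with $s=1$ and $p\mid d$.** Here $p>n/3$. By (1), either $p$ divides the nonzero integer $\prod_{i\le r}(1+\alpha_i)$, which has size $n^{O(1)}$, or $p$ divides $1+a_i$ for an integral root $a_i$. In the latter case $n/4\le a_i\le2n$, and by Lemma 3 there are boundedly many such roots. So there are $O(1)$ such primes, and they contribute $O(\log n)$.
* **Terms with $s=1$ and $p\nmid d$.** The nonzero ones have $n-r<p\le L$ and $\lfloor L/p\rfloor=1$. By the prime number theorem they contribute at most $n/4+o(n)$.

Thus $D\le\exp(n/4+o(n))$. By (7), every conjugate of the nonzero algebraic integer $D\beta$ has absolute value at most
$$\exp\Bigl(\frac n8(2-\log10)+o(n)\Bigr).$$
Since $\log10>2$, this is eventually less than $1$. The norm of $D\beta$ is then a nonzero integer of absolute value less than $1$, which is impossible. This proves Proposition 2 and Theorem A. ∎

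## 5. Large index

### Proof of Theorem B

Replacing $\mathbb P^N$ by the span of $X$, we may assume that $X$ is nondegenerate and $c\ge2$. Put $e=n+1-\iota$. The globally generated bundle $E=\mathcal N(-1)$ has $c_1(E)=eh$, and the hypothesis reads
$$n\ge2e+c.$$
By (L), the variety $\mathcal L$ of lines through a general point $x$ has dimension
$$q=n-1-e\ge e+c-1.$$

Intersecting these lines with a hyperplane not containing $x$ identifies $\mathcal L$ with a subvariety of $X$. Let $\pi:\mathcal U\to\mathcal L$ be the universal line, and let $\mathcal E$ be the pullback of $E$ to $\mathcal U$. The point $x$ and the hyperplane give disjoint sections $\sigma_0$ and $\sigma_\infty$ of $\pi$. Restriction to $\sigma_\infty$ shows that $\mathcal O_{\mathcal U}(\sigma_\infty-\sigma_0)=\pi^*\mathcal O_{\mathcal L}(1)$.

On each line, $E$ is a sum of line bundles of nonnegative degrees adding up to $e$. So $F=\pi_*\mathcal E(-\sigma_\infty)$ is a vector bundle of rank $e$, and $\pi_*\mathcal E(-\sigma_0)=F(1)$. Restriction to the two sections gives exact sequences
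$$0\to F\to\pi_*\mathcal E\to E|_{\mathcal L}\to0,\qquad 0\to F(1)\to\pi_*\mathcal E\to E_x\otimes\mathcal O_{\mathcal L}\to0.\tag{9}$$

**The composite $F\to E_x\otimes\mathcal O_{\mathcal L}$ is surjective.** The bundle $E^\vee$ is a subbundle of the trivial bundle of linear forms. Its fibre at a point consists of the forms vanishing on the embedded tangent space there. A nonzero $w\in E_x^\vee$ defines a section $s_w$ of $F^\vee$, and we must show that $s_w$ has no zero.

For $\ell\in\mathcal L$, write $E|_\ell=\mathcal O^s\oplus A$ with $A$ ample. The image of the fibre $F_\ell$ in $E_x$ is $A_x$. So if $s_w(\ell)=0$, then $w$ extends to a section of $E^\vee|_\ell$. This section is a constant linear form, so the hyperplane $w=0$ is tangent to $X$ all along $\ell$.

If $s_w$ has a zero, its zero locus has dimension at least $q-e\ge c-1$. The hyperplane is then tangent to $X$ along a cone of dimension at least $c$. This contradicts (Z).

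Surjectivity gives $e\ge c$ and $c_e(F)=0$. In particular $n\ge3c$, so the polar roots are defined.

**The polar roots are integers.** Using intersection numbers on $\mathcal L$, define the monic polynomial
$$\Phi(t)=\sum_{j=0}^e\frac{c_j(F)\,h^{q-j}}{h^q}\,t^{e-j}.$$
The corresponding polynomial for $F(1)$ is $\Phi(t+1)$. By (9),
$$c(F(1))=c(F)\prod_i(1+a_ih).$$
For $j\le q$, multiply the part of degree $j$ by $h^{q-j}$. This shows that the coefficients of $t^{e+c-j}$ agree on the two sides of
$$t^c\,\Phi(t+1)=\Phi(t)\prod_i(t+a_i).\tag{10}$$
Since $q\ge e+c-1$, only the constant terms remain. Both vanish, because $\Phi(0)=0$. So (10) holds.

The polynomials $\Phi(t)$ and $\Phi(t+1)$ have the same number of roots in each coset of $\mathbb Z$ in $\mathbb C$. Hence (10) forces every $a_i$ to be an integer.

Finally $\iota>N/2\ge c$, so $(*)$ holds and Proposition 1 applies. ∎

### Proof of Theorem C

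With $e=n+1-\iota$, the hypothesis reads $n\ge4e-1$. If $e\le1$, then $X$ is a linear space or a quadric [KO]. So assume that $e\ge2$ and that $X$ is nondegenerate. Then $n\geq 7$ and (L) applies.

For general $x$, the variety $\mathcal L\subset\mathbb P^{n-1}$ is smooth and nondegenerate of dimension $n-1-e$. Since $\frac32(n-1-e)+1>n-2$, (Z) gives $\operatorname{Sec}\mathcal L=\mathbb P^{n-1}$. A general $v\in T_xX$ is therefore a sum $v_1+v_2$ of nonzero vectors in the affine cone $\widehat{\mathcal L}$.

Let $\mathrm{II}:S^2T_xX\to\mathcal N_x$ be the second fundamental form. It is nonzero because $X$ is not linear, and $\mathrm{II}(u,u)=0$ for $u\in\widehat{\mathcal L}$. Differentiating, we see that $\mathrm{II}(v_i,\cdot)$ kills $T_{v_i}\widehat{\mathcal L}$, so it has rank at most $e$. The images of these two maps share the nonzero vector $\mathrm{II}(v_1,v_2)=\frac12\mathrm{II}(v,v)$. Hence
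$$\operatorname{rank}\mathrm{II}(v,\cdot)\le2e-1.$$

If $\varphi$ is a local parametrization of $X$ in an affine chart, then $(s,v)\mapsto\varphi(s)+d\varphi_s(v)$ parametrizes $\operatorname{Tan}X$. Its differential has rank $n+\operatorname{rank}\mathrm{II}(v,\cdot)$. So $\dim\operatorname{Tan}X\le n+2e-1<2n$. By (FH),
$$\dim\operatorname{Sec}X\le n+2e-1<3n/2+1.$$
Now (Z) gives $\operatorname{Sec}X=\mathbb P^N$, so $c\le2e-1$. Therefore $2e+c\le4e-1\le n$, and Theorem B applies. ∎

## 6. Proof of Theorem D

Condition $(*)$ holds: for $c=2$ because $n\ge6$, and for $c\ge3$ because $2^c-3\ge c$. By Proposition 1, it suffices to show that the $d_i$ are integers.

We have $1\le\iota\le N$. For $-\iota\le j\le0$, Kodaira vanishing and Serre duality show that $\chi(\mathcal O_X(j))$ equals $1$ for $j=0$, equals $(-1)^n$ for $j=-\iota$, and vanishes otherwise. These values are exactly the contribution to (4) of $\Sigma=\emptyset$ and $\Sigma=\{1,\dots,c\}$. Therefore
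$$\sum_{z\in\mathbb C}\mu(z)\binom{N+j-z}{N}=0\qquad(-\iota\le j\le0),$$
where $\mu(z)$ is the sum of $(-1)^{|\Sigma|}$ over the proper nonempty subsets $\Sigma$ with $d_\Sigma=z$. The support of $\mu$ has at most $2^c-2\le\iota+1$ points.

Write $N!\binom{N+j-z}{N}=Q(z)P_j(z)$, where
$$Q(z)=\prod_{s=1}^{N-\iota}(s-z),\qquad P_j(z)=\prod_{s=j+1}^{0}(s-z)\prod_{s=N-\iota+1}^{N+j}(s-z).$$
For integers $i,j\in[-\iota,0]$, we have $P_j(i)=0$ exactly when $i>j$. So the $P_j$ form a basis of the polynomials of degree at most $\iota$. By interpolation, $\mu(z)Q(z)=0$ for every $z$. Hence $\mu$ is supported on $\mathbb Z$.

Consequently the function $\prod_i(1-\exp(d_it))$ has period $2\pi\sqrt{-1}$. It vanishes to order $c$ at $0$, and so also at $2\pi\sqrt{-1}$. Each of its $c$ factors has only simple zeros, because $d_i\neq 0$ by (1). So every factor vanishes at $2\pi\sqrt{-1}$, and every $d_i$ is an integer. ∎
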